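\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H^2}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Many local maxima of the systole function]{Many local maxima of the systole function: logarithmic heights and arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fortier Bourque and Rafi found super-exponentially many local maxima of the systole function on $\M_g$ for $g$ in certain arithmetic progressions, all at heights $O(\log\log g)$. We raise these heights to $\log g-\log\log g-O(1)$, where we find at least $(\beta g)^g$ local maxima for infinitely many $g$. We also construct a new family, of bounded height, which contains super-exponentially many local maxima in the remaining large genera. All the surfaces counted have trivial automorphism group. In the other direction, the systole function has at most $g^{8g+o(g)}$ critical points, so the logarithm of the number of local maxima has order $g\log g$. Finally, the highest local maximum has height at least $\frac43\log g-O(1)$ in every genus.
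\end{abstract}

\maketitle

\section{Introduction}

Let $\M_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g\geq2$. The shortest closed geodesics on $X\in\M_g$ are its \emph{systoles}, and their length $\sys(X)$ is its \emph{height}. The function $\sys$ attains a maximum on $\M_g$, which is at most $2\log(4g-2)$ by a comparison of areas. Buser and Sarnak \cite{BS} showed that this maximum is at least $\frac43\log g-O(1)$ along a sparse sequence of genera.

The study of the other local maxima goes back to Schmutz \cite{Sch93}. To our knowledge, the largest known families are due to Fortier Bourque and Rafi \cite{FBR}. Call a surface \emph{asymmetric} if it has no orientation-preserving isometry besides the identity. They found heights $L_n=4n\log(1+\sqrt2)+O(1)$ with the following property: if $n\geq3$ divides $2(g-1)$ and $g$ is large in terms of $n$, then $\M_g$ contains at least $\alpha_n(\beta g)^{(1-2/n)g}$ asymmetric local maxima at height $L_n$. Here $1/\alpha_n$ is triply exponential in $n$.

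That result has two limitations. First, the surfaces are modelled on graphs whose girth is exponential in $n$, so their height is $O(\log\log g)$. The authors suggest that logarithmic growth might be within reach, and leave this open. Second, the count does not cover all genera. If $g-1$ is a large prime, their construction gives a single local maximum. Our first two theorems address these points in turn.

\begin{introthm}\label{A}
There are constants $C,\beta>0$ such that if $n\geq3$ divides $2(g-1)$ and $g\geq CL_ne^{L_n}$, then $\M_g$ contains at least
\[
(\beta g)^{\left(1-\frac2n\right)g}
\]
asymmetric local maxima of $\sys$ at height $L_n$.
\end{introthm}

For the smallest permitted genus we have $L_n\geq\log g-\log\log g-O(1)$ and $g^{2/n}=O(1)$, so there are at least $(\beta'g)^g$ local maxima at this height. By the area bound, the range of heights is optimal up to a factor $2+o(1)$.

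\begin{introthm}\label{B}
For every large $g$, the space $\M_g$ contains at least $g^{g/3-o(g)}$ asymmetric local maxima of $\sys$ of height less than $10$.
\end{introthm}

Akrout \cite{Akr} proved that $\sys$ is a topological Morse function, and Gao \cite{Gao} bounded its number of critical points by $(6g)^{O(g^{7/2})}$. We reduce this to the scale of the lower bounds.

\begin{introthm}\label{C}
There is a constant $C$ such that for all $g\geq 2$ and $L\geq2$, the number of critical points of $\sys$ in $\M_g$ of height at most $L$ is at most $g^{2g}e^{3Lg}L^{Cg}$. In particular, there are at most $g^{8g+o(g)}$ critical points.
\end{introthm}

Thus the number $N(g)$ of local maxima in $\M_g$ satisfies
\begin{equation}\label{eq:order}
\tfrac13-o(1)\leq\frac{\log N(g)}{g\log g}\leq 8+o(1)
\end{equation}
as $g\to\infty$ through all integers. Our last result concerns the highest of them.

\begin{introthm}\label{D}
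There is a constant $C$ such that $\max_{\M_g}\sys\geq\frac43\log g-C$ for every $g\geq2$.
\end{introthm}

The coefficients previously obtained in every genus were $19/120$ by Katz and Sabourau \cite{KS}, $2/9$ by Liu and Petri \cite{LP}, and $1$ by Cai \cite{Cai}. A conjecture of Schmutz Schaller \cite{Sch98} says that $4/3$ is the best possible. A proof of that conjecture for large genus is claimed in the preprint \cite{BM}, which we do not use.

\subsection*{How many local maxima are there?}

The Euler characteristic of $\M_g$ \cite{HZ} forces $\sys$ to have at least $g^{2g-o(g)}$ critical points, and it is natural to guess that $N(g)=g^{2g+o(g)}$. We neither prove nor disprove this. The lower bound in \eqref{eq:order} improves to $1$ along the sequence given by Theorem \ref{A}, and the upper bound improves to $2$ for heights $o(\log g)$. We also do not know whether there are many local maxima of logarithmic height in every genus.

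\subsection*{Proof outline}

The surfaces of \cite{FBR} can be described as orientable doubles of surfaces made of M\"obius bands, each tiled by octagons. Their systoles are then products of two orientation-reversing isometries. From this point of view we give a short proof of local maximality which needs no assumption on the girth.

For Theorem \ref{A}, we replace the girth by the hyperbolic length of cycles and run a switching argument in the manner of Erd\H os and Sachs \cite{ES}. Arguments of that kind were brought to hyperbolic surfaces by Petri and Walker \cite{PW} and Petri \cite{Pet}, and their use here is suggested in \cite{FBR}. Related counts appear in \cite{LS,LP}. The difficulty is that the pieces have diameter about half the systole, so that an ordinary switch can create short curves.

For Theorem \ref{B}, we replace the octagon by a hexagon with two very sharp corners. These corners gather at only one or two points of the surface, which changes the residue of the genus modulo $3$.

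Theorem \ref{C} combines the count of triangulations of Kahn and Markovi\'c \cite{KM} with Carath\'eodory's theorem. Theorem \ref{D} combines a gluing of Akrout and Muetzel \cite{AM} with the Ahlfors--Schwarz lemma and some additive number theory.

\subsection*{Organization}

Section \ref{sec:construction} describes both families of surfaces. Sections \ref{sec:rigid} and \ref{sec:max} show that they are local maxima, and Section \ref{sec:isom} tells them apart. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section \ref{sec:count}. Section \ref{sec:top}, which is independent of the others, proves Theorem \ref{D}. Statement numbers from \cite{FBR} refer to the arXiv version of July 2018.

\section{The construction}\label{sec:construction}

\subsection{Trigonometry}

In $\mathrm{PGL}_2(\R)$, a glide reflection of length $2x$ has the form $\sinh x\,I+\cosh x\,N$, where $N$ is the reflection in its axis. Taking traces gives two formulas. The product of this glide reflection with the reflection in a disjoint line at distance $p$ from its axis is a translation of length $a$, where
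\begin{equation}\label{eq:a}
\cosh(a/2)=\cosh x\cosh p.
\end{equation}
If $T$ and $T'$ are glide reflections of lengths $2x$ and $2x'$ whose axes cross at $o$, and the angle at $o$ between $To$ and $T'^{-1}o$ is $\theta$, then $TT'$ is a translation of length $c$, where
\begin{equation}\label{eq:c}
\cosh(c/2)=\sinh x\sinh x'-\cos\theta\cosh x\cosh x',
\end{equation}
provided that the right-hand side exceeds $1$.

Next, consider a line inside a sector of angle $\pi-\theta$, at distances $p$ and $p'$ from the two lines bounding the sector. Its common perpendicular with the first of these lands at distance $u$ from the apex, where
\begin{equation}\label{eq:u}
\sinh u=\frac{\cosh p'-\cos\theta\cosh p}{\sin\theta\sinh p}.
\end{equation}
This follows by writing $\cosh p'$ as a product of unit normals in Minkowski space.

\subsection{The tile}

Let $0<\theta<\pi$ and $\sinh u>\tan(\theta/2)$. Draw two lines through a point $o$, called the \emph{axes}, which cut $\HH$ into two \emph{white} quadrants of angle $\theta$ and two \emph{black} quadrants of angle $\pi-\theta$. The bisectors of these quadrants are the white and black \emph{diagonals}. Erect the four perpendiculars to the axes at distance $u$ from $o$. The two which enter a given black quadrant have a common perpendicular, called a \emph{seam}. Its length $\sigma$ and its distance $p$ to the axes satisfy
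\begin{equation}\label{eq:tile}
\cosh(\sigma/2)=\cosh u\cos(\theta/2),\qquad \coth p=\sinh u\cot(\theta/2).
\end{equation}
Put $\omega=\cosh u\sin(\theta/2)$. We use two kinds of \emph{tiles}.
\begin{itemize}
\item If $\theta=\pi/2$, the white quadrants contain seams too, and we obtain a right-angled \emph{octagon}. In this case every statement involving colors is meant for both colorings.
\item If $\omega=\cos(\pi/W)$ for an integer $W\geq4$, the two perpendiculars entering a white quadrant meet at a \emph{white vertex} with angle $2\pi/W$, and we obtain a \emph{hexagon}. We also allow $W=\infty$, in which case the white vertices are ideal.
\end{itemize}
The four edges of a tile that are not seams are its \emph{sides}.

The mirrors of the tile cut it into copies of a quadrilateral $Q$ with three right angles. The fourth angle is $\pi/4$ for the octagon and $\pi/W$ for the hexagon. Let $\Lambda$ be the reflection group of $Q$. In the corresponding tiling of $\HH$, the axes line up into geodesics called \emph{walls}, and the seams line up into \emph{seam lines}. Folding $\HH$ onto $Q$ shows that a wall and a seam line are at distance at least $p$, with equality exactly when they meet a common tile. A path between distinct seam lines must meet a wall, so it has length at least $2p$.

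\subsection{Gluing bands according to a graph}

Let $n\geq3$, with $n=3$ if the tile is a hexagon. Reflecting a tile repeatedly in the sides that cross one wall gives an infinite row of tiles. This row is invariant under the glide reflection of length $2nu$ along the wall. The quotient is a M\"obius band made of $n$ tiles, which we call a \emph{band}.

Let $\Gamma$ be a connected $n$-regular graph with $V$ vertices and $E$ edges. Take a band for each vertex and match its tiles with the half-edges at that vertex. For each edge, identify the two corresponding tiles by an isometry which makes the cores of the two bands cross. This gives a surface $S$ whose boundary consists of seams. Let $X$ be its orientable double, obtained from the orientation cover by identifying the two preimages of each boundary point. It has an orientation-reversing involution $\rho$ with $X/\rho=S$. When $\Gamma$ is the infinite $n$-regular tree, we write $\Sigma$ instead of $X$.

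For octagons, the double of a tile is the \emph{cross} of \cite{FBR}, the double of a band is the \emph{ring}, and $\Sigma$ is the \emph{tree of rings}. The genus of $X$ is $E+1$.

For hexagons, a band has three white vertices, each shared by two of its tiles. They are arranged like the three corners at a vertex of a cubic ribbon graph, with the two white vertices of a tile playing the role of the two borders of a ribbon. The two ways to identify a pair of tiles differ by a half-turn, which exchanges these vertices. Hence the gluings correspond to the ribbon structures on $\Gamma$, orientable or not. The white vertices of $S$ correspond to the faces, and the number of tile corners at a white vertex is the length of the face. If there are $F$ faces, all of length $W$, then $X$ is a smooth closed hyperbolic surface. Since $\chi(S)=F-E$, its genus satisfies
\begin{equation}\label{eq:genus}
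g=E-F+1,\qquad W=2E/F.
\end{equation}

In both cases, write $X=\HH/\pi$ and $S=\HH/\hat\pi$ with $\pi<\hat\pi<\Lambda$. The group $\hat\pi$ contains the reflection $\rho_s$ in each seam line $s$, and the two glide reflections $T_v^{\pm1}$ of length $2nu$ along each wall $v$. We define two sets of closed geodesics on $X$.
\begin{itemize}
\item The \emph{$a$-curves} are given by $T_v^{\pm1}\rho_s$, where $v$ and $s$ meet a common tile.
\item The \emph{$c$-curves} are given by $T_vT_w$, where $v$ and $w$ cross at a point $o$ and are directed so that $T_vo$ and $T_w^{-1}o$ lie on the two rays bounding a white quadrant.
\end{itemize}
Their lengths $a$ and $c$ are given by \eqref{eq:a} and \eqref{eq:c} with $x=x'=nu$. Our $a$-curves comprise both the $a$-curves and the $b$-curves of \cite{FBR}.

\subsection{Choosing the parameters}

The equation $a=c$ reads
\begin{equation}\label{eq:tie}
\cosh p=(1-\cos\theta)\cosh nu-\frac1{\cosh nu}.
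\end{equation}
For fixed $\theta$, as $u$ increases, the left side decreases from $\infty$ to $1$ and the right side increases to $\infty$, both with non-zero derivative. So there is a unique solution $u(\theta)$, analytic on $(0,\pi)$. From now on, our tiles satisfy \eqref{eq:tie}.

For the octagon, $p$ and $a$ are the numbers $t_n$ and $L_n$ of \cite{FBR}. We use the following facts from \cite[Lemmas 2.4, 2.8, 6.1 and Proposition 2.13]{FBR}. When the octagon is deformed through right-angled octagons with $\theta=\pi/2$, the derivatives of $a$ and $c$ at $p=t_n$ are non-zero and of opposite signs. We have $t_n\to\infty$ and $L_n=4t_n+O(1)$. The systoles of the tree of rings are its $a$- and $c$-curves.

We now prove the analogous facts for hexagons.

\begin{lem}\label{lem:param}
Let $n=3$. There is a solution of \eqref{eq:tie} with $\omega=1$. It satisfies $\theta<\pi/2$, $\sinh^2(\sigma/2)<1/50$ and $a<\min(4p,10)$. Moreover, $\partial a/\partial u<0<\partial c/\partial u$ there, where $\omega$ is held fixed.
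\end{lem}

\begin{proof}
Let $\omega=1$ and $y=\sinh^2u$. Then $\coth p=y=\cosh^2(\sigma/2)$, so $y$ ranges over $(1,\infty)$ and $\theta<\pi/2$. We have
\[
\cosh(a/2)=(4y+1)\sqrt{1+y}\,\cosh p,\qquad \cosh(c/2)=2(4y+1)^2-1.
\]
Thus $a>c$ for $y$ near $1$ and $a<c$ for large $y$. Where $a=c$, we get
\[
\cosh p>\frac{8y+1}{\sqrt{1+y}}>6.
\]
Hence $y<1.02$ and $\cosh(a/2)<51$, while $\cosh2p>71$ and $\cosh 5>74$. Clearly $\partial c/\partial u>0$, and
\[
\frac{\partial}{\partial u}\log\cosh(a/2)=3\tanh3u-2\coth u\sinh^2p<0.\qedhere
\]
\end{proof}

Fix this ideal hexagon and let $L_*$ be the common value of $a$ and $c$. Numerically, $L_*\approx9.204$. By the implicit function theorem, for all large $W$ there is a solution of \eqref{eq:tie} with $\omega=\cos(\pi/W)$, tending to the ideal hexagon as $W\to\infty$. These are the hexagons we use. The inequalities of Lemma \ref{lem:param} remain true for them.

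\subsection{Systoles}

\begin{prop}\label{prop:tree}
For the ideal hexagon, every non-trivial element of $\pi_1(\Sigma)$ is hyperbolic of length at least $L_*$, with equality only for the $a$- and $c$-curves.
\end{prop}

\begin{proof}
We first claim that a non-trivial loop in $S=\Sigma/\rho$, other than the core of a band traversed once, has length at least $L_*$, with equality only for the $c$-curves. Note that
\begin{equation}\label{eq:Lstar}
\cosh(L_*/2)=\sin^2(\theta/2)\cosh6u-\cos^2(\theta/2).
\end{equation}
This is less than $\cosh 6u$, which settles the case of proper powers of a core.

The surface $S$ retracts onto the $4$-valent graph formed by the cores, so we represent the loop by a non-backtracking loop in that graph. Let
\[
M_0=\begin{pmatrix}\cosh u&\sinh u\\ \sinh u&\cosh u\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
N=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
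\]
Advancing by $u$, turning by $\phi$ and advancing by $u$ again has matrix
\[
M_\phi=M_0^{1/2}\big(\cos\tfrac\phi2\,I+\sin\tfrac\phi2\,J\big)M_0^{1/2}=\cos\tfrac\phi2\,M_0+\sin\tfrac\phi2\,J.
\]
The holonomy of the loop is a product of such matrices with $|\phi|\in\{0,\theta,\pi-\theta\}$, followed by $N$ if the loop is one-sided. Since $\cosh u\cos(\phi/2)\geq\omega=1$, each $M_\phi-I$ is non-zero and has non-negative entries. Deleting a factor $M_\phi$ therefore decreases the trace, strictly so if a factor $M_0$ remains.

Suppose that the loop turns somewhere. Its maximal straight runs lie in bands which form a closed walk in the tree. This walk spans a finite subtree with at least two leaves. At a leaf, the run begins and ends in the same tile, so it goes all the way around the band. Hence we can delete factors until we are left with $M=M_0^2M_\phi M_0^2M_{\phi'}$, or with $MN$, where $\phi,\phi'\neq0$. We compute
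\[
\tfrac12\tr M=\cos\tfrac\phi2\cos\tfrac{\phi'}2\cosh6u-\sin\tfrac\phi2\sin\tfrac{\phi'}2,\qquad
\tfrac12\tr MN=\cos\tfrac\phi2\cos\tfrac{\phi'}2\sinh6u.
\]
As $\theta<\pi/2$, the second number exceeds \eqref{eq:Lstar}. The first is at least \eqref{eq:Lstar}, with equality only if both turns go around white quadrants. If in addition nothing was deleted, the loop is a $c$-curve. This proves the claim.

The claim covers the loops in $\Sigma$ that avoid the seams, and in particular it rules out parabolic elements. A closed geodesic that crosses the seams at least twice has length at least $4p>L_*$. One that crosses them once is given by $T\rho_s$, where $T$ is an orientation-reversing element of $\pi_1(S)$ and $s$ bounds the universal cover of $S$. By \eqref{eq:a} and the claim, it is longer than $L_*$ unless $T=T_v^{\pm1}$ for a wall $v$ at distance $p$ from $s$. In that case it is an $a$-curve.
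\end{proof}

\begin{prop}\label{prop:closed}
There is a constant $K$ such that if $W$ is large and $\Gamma$ is a finite connected cubic ribbon graph of girth larger than $K$ whose faces all have length $W$, then the systoles of $X$ are its $a$- and $c$-curves.
\end{prop}

\begin{proof}
Let $\gamma$ be a closed geodesic of length at most $a$. The white quadrants of the tiles around a white vertex form a disk, so $\gamma$ meets a closed black quadrant. Hence a period of $\gamma$ lifts to a ball of bounded radius around the center of a tile. As $W\to\infty$, the tiling of such a ball converges to its tiling by ideal hexagons. So $\gamma$ avoids the white vertices and crosses at most $K$ tiles, for some $K$ independent of $W$.

Topologically, the surface $\Sigma$ of Proposition \ref{prop:tree} covers the complement of the white vertices in $X$. By the assumption on the girth, $\gamma$ lifts to a non-trivial loop in $\Sigma$. Up to symmetry, there are finitely many homotopy classes of loops crossing at most $K$ tiles, and their traces depend continuously on the tile. If $W$ is large, the lift therefore has length at most $L_*$ for the ideal hexagon, so it is an $a$- or $c$-curve.
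\end{proof}

\section{The systoles detect all infinitesimal deformations}\label{sec:rigid}

Let $X$ be a closed surface built from either tile, let $A$ be the adjacency matrix of $\Gamma$, and set
\begin{equation}\label{eq:lambda}
\lambda=n\left(\cos\theta+\frac{\sin^2\theta}{2\sinh^2p}\right)-\frac{\sin^2\theta}{2\tanh u\tanh nu}.
\end{equation}
For the octagon, $\tanh nu>\tanh u>1/\sqrt2$, so that $\lambda>-1$.

\begin{prop}\label{prop:rigid}
Suppose that the tile is an octagon, or that $\lambda$ is not an eigenvalue of $A$. Then the differentials of the lengths of the $a$- and $c$-curves span the cotangent space to Teichm\"uller space at $X$.
\end{prop}

\begin{proof}
The involution $\rho$ permutes these curves. So it suffices to show that a tangent vector annihilated by all the differentials vanishes if it is either even or odd under $\rho$. Let $U$ be a component of the complement of the seam lines in $\HH$. Any two tiles in $U$ are connected through sides, and $\hat\pi$ is generated by the stabilizer of $U$ together with the reflections in $\partial U$.

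\smallskip
\emph{Even vectors.} An even vector is tangent to a deformation of $\hat\pi$. The walls and seam lines move with it, as the axes of the $T_v$ and $\rho_s$. Let $2x_v$ be the length of $T_v$, which depends only on the corresponding vertex of $\Gamma$. We denote derivatives by dots and put $\tau=\tanh nu$.

Consider a tile with walls $v$ and $w$, and a seam line in one of its black quadrants, at distances $p_v$ and $p_w$ from them. Since the lengths \eqref{eq:a} and \eqref{eq:c} are stationary,
\begin{equation}\label{eq:dots}
\dot p_v=-\tau\coth p\;\dot x_v,\qquad \dot p_w=-\tau\coth p\;\dot x_w,\qquad
-\sin\theta\;\dot\theta=\tau(1-\cos\theta)(\dot x_v+\dot x_w).
\end{equation}
Let $u_{vw}$ be the distance along $v$ from $v\cap w$ to the common perpendicular of $v$ and the seam line. Substituting \eqref{eq:dots} in the logarithmic derivative of \eqref{eq:u} gives
\[
\coth u\;\dot u_{vw}=\tau\left(\frac{\dot x_v}{\sinh^2p}+\frac{2}{\sin^2\theta}\big(\cos\theta\;\dot x_v-\dot x_w\big)\right),
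\]
whichever seam of the tile was chosen. Consecutive tiles along $v$ meet a common seam line, so the distance between consecutive crossings on $v$ is a sum of two such terms. Summing over a period gives $\dot x_v=\sum_w\dot u_{vw}$, which rearranges to $A\dot x=\lambda\dot x$.

For the hexagon, this forces $\dot x=0$ by hypothesis. For the octagon, the last equation in \eqref{eq:dots} holds for two supplementary angles, so $\dot x_v+\dot x_w=0$ along every edge. Thus $A\dot x=-n\dot x$, and $\dot x=0$ because $\lambda>-1$.

Now \eqref{eq:dots} shows that the walls and seam lines of each tile move by a single Killing field to first order. Two tiles with a common side share a wall and a seam line, so their Killing fields agree. After subtracting this field, all walls and seam lines meeting $\overline U$ are stationary. Hence so are the generators of $\hat\pi$.

\smallskip
\emph{Odd vectors.} Let the isometries of $\HH$ act linearly on $\R^{2,1}$. The adjoint representation is $\R^{2,1}\otimes\det$, so the odd vectors form the space $H^1(\hat\pi,\R^{2,1})$. A cocycle $\zeta$ defines an affine action $z\mapsto hz+\zeta(h)$, and we must show that this action has a fixed point.

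A translation $\gamma$ of $\HH$ fixes the unit normal $\xi(\gamma)$ to its oriented axis, and
\begin{equation}\label{eq:xi}
\xi(\gamma^{-1})=-\xi(\gamma),\qquad \xi(h\gamma h^{-1})=\det(h)\,h\,\xi(\gamma).
\end{equation}
The derivative of the length of $\gamma\in\pi$ is a non-zero multiple of the Margulis invariant $\langle\zeta(\gamma),\xi(\gamma)\rangle$; see \cite{GM}. Suppose that $\gamma=TT'$, where $T$ and $T'$ have affine fixed points $z$ and $z'$. Then $\zeta(\gamma)=(1-T)(z-z')+(1-\gamma)z'$. With $\xi=\xi(\gamma)$, we have $T^{-1}\xi=T'\xi$, so
\begin{equation}\label{eq:margulis}
\langle\zeta(\gamma),\xi\rangle=\langle z-z',\mu\rangle,\qquad\text{where }\mu=\xi-T^{-1}\xi=\xi-T'\xi.
\end{equation}

The eigenvalues of $T_v$ are $-1$ and $e^{\pm2nu}$. Hence $T_v$ has a unique affine fixed point $z_v$, and $\mu\neq0$ whenever $T=T_v$. The affine fixed set of $\rho_s$ is a plane $\Pi_s$ orthogonal to the normal of $s$. For $\gamma=T_v\rho_s$, the vector $\mu$ is a multiple of that normal. So the $a$-curves tell us that $z_v\in\Pi_s$ whenever $v$ and $s$ meet a common tile.

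Next let $\gamma=T_vT_w$ be a $c$-curve, with $v\cap w=\{o\}$. The half-turn $H$ about $o$ conjugates $\gamma$ to $(T_w\gamma T_w^{-1})^{-1}$, so $H\xi=T_w\xi$ by \eqref{eq:xi}. Thus $\mu=\xi-H\xi$ is tangent to $\HH$ at $o$. The reflection in the white diagonal conjugates $\gamma$ to $\gamma^{-1}$, so it fixes $\xi$, and it commutes with $H$. Hence $\mu$ points along the white diagonal. The normals of the two black seams span the orthogonal complement of that direction. Since $z_v-z_w$ is orthogonal to all three vectors, $z_v=z_w$.

It follows that $z_v$ is the same point for all walls in $U$. This point is fixed by the stabilizer of $U$, and it lies in $\Pi_s$ for every $s\subset\partial U$. So it is fixed by $\hat\pi$.
\end{proof}

\section{Every deformation shortens a systole}\label{sec:max}

\begin{thm}\label{thm:max}
Suppose that the systoles of $X$ are its $a$- and $c$-curves, and that the hypothesis of Proposition \ref{prop:rigid} holds. Then $X$ is a strict local maximum of $\sys$.
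\end{thm}

\begin{proof}
Let $f_a$ and $f_c$ be the total lengths of the $a$-curves and of the $c$-curves, as functions on Teichm\"uller space. By Gardiner's formula \cite{Gar}, $df_a$ is represented by a constant multiple of the quadratic differential
\[
\sum\frac{(\alpha-\alpha')^2\,dz^2}{(z-\alpha)^2(z-\alpha')^2},
\]
where $\{\alpha,\alpha'\}$ ranges over the pairs of endpoints of all lifts of $a$-curves. This family of lines is invariant under $\Lambda$. So is the differential, with reflections acting anti-linearly. The same holds for $df_c$.

The $\Lambda$-invariant holomorphic quadratic differentials form a real line, because a quadrilateral with given angles has one modulus. Hence $df_a$ and $df_c$ are proportional. They take opposite signs on the deformation of $X$ obtained by varying $Q$, by \cite{FBR} for octagons and by Lemma \ref{lem:param} for hexagons. Therefore $df_c+\kappa\,df_a=0$ for some $\kappa>0$.

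If no systole has negative derivative along a tangent vector, this relation forces all the derivatives to vanish, and the vector is zero by Proposition \ref{prop:rigid}. Compactness of the unit sphere now shows that $X$ is a strict local maximum.
\end{proof}

\section{Isometries preserve the tiling}\label{sec:isom}

The following lemma applies to our hexagons, and to the octagons for large $n$.

\begin{lem}\label{lem:isom}
Suppose that $\sinh^2(\sigma/2)<1/5$. Let $X$ and $X'$ be closed surfaces built from the same tile, whose systoles are their $a$- and $c$-curves. Then every orientation-preserving isometry $X\to X'$ lifts to an element of $\Lambda$.
\end{lem}

\begin{proof}
The lifts of the systoles form the same locally finite family of lines for both surfaces. The orientation-preserving isometries preserving this family form a Fuchsian group $\Lambda'$. It contains the orientation-preserving subgroup $\Lambda^+$ of $\Lambda$, which has signature $(0;2,2,2,k)$ with $k\geq4$. By Singerman's list \cite{Sin}, a Fuchsian group properly containing a group of this signature is a triangle group.

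The group $\Lambda^+$ contains a translation of length $\sigma$ along a seam line. In a Fuchsian group, two translations of lengths $\ell$ and $\ell'$ with crossing axes satisfy $\sinh(\ell/2)\sinh(\ell'/2)\geq\cos(3\pi/7)>1/5$ \cite[Theorem 11.6.8]{Bea}. So the seam line crosses none of its images under $\Lambda'$. This is impossible for an axis in a triangle group, whose quotient has no simple closed geodesic. Hence $\Lambda'=\Lambda^+$.
\end{proof}

\section{Counting local maxima}\label{sec:count}

\subsection{Estimates in the tree of rings}

In this subsection and the next, the tile is the octagon and $n$ is larger than an absolute constant. Write $t=t_n$ and $L=L_n$. By \eqref{eq:tile}, $u$ is bounded and $\sigma$ is comparable to $e^{-t}$. All implied constants are absolute.

Let $G$ be the group of orientation-preserving isometries of $\Sigma$ that preserve the tiling. Every such isometry between two rings of $\Sigma$ extends to a unique element of $G$. For $h\in G$, put $|h|=\inf_{z\in\Sigma}d(z,hz)$.

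\begin{lem}\label{lem:growth}
There are numbers $R>L$ and $B=O(Le^L)$ such that, for every cross $x$ in $\Sigma$:
\begin{enumerate}
\item the diameter of $x$ is at most $R/2$;
\item at most $B/2$ crosses lie within distance $R/2$ of $x$;
\item at most $B/2$ elements of $G$ move some point of $x$ by at most $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The diagonals of the two octagons in $x$ form four arcs of equal length $2t+O(1)$ joining their centers, and every point of $x$ is within $O(1)$ of these arcs. So $x$ has diameter at most $2t+O(1)$, and (1) holds with $R=L+O(1)$.

Every point of a cross is within $t+O(1)$ of one of its centers. So each cross in (2) has a center within $R+O(1)$ of a center of $x$. The centers are uniformly separated in $\HH$, hence there are $O(e^R)$ such crosses.

For (3), it suffices to show that $O(te^R)$ elements of $\Lambda$ move a point of $Q$ by at most $R$. For each integer $0\leq j\leq t$, let $z_j$ be the point at distance $j$ from the seam on the side of $Q$ of length $t$. Every point of $Q$ is within $O(1)$ of some $z_j$, and point stabilizers have bounded order. So it is enough to show that $O(e^R)$ points of $\Lambda z_j$ lie within $R'=R+O(1)$ of $z_j$.

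Each point of this orbit is at distance $j$ from a seam line, and the feet of these points on a given seam line are spaced $\sigma$ apart. Consider a seam line at distance $\delta$ from $z_j$. If one of its orbit points is within $R'$ of $z_j$, then $\delta\leq R'+j$, and the distance $y$ between the feet of the two points satisfies
\[
\cosh R'\geq\cosh\delta\cosh j\cosh y-\sinh\delta\sinh j\geq\tfrac12y^2\cosh\delta\cosh j.
\]
Thus the line contributes $O(e^{t+(R-\delta-j)/2})$ points. Note that this bound is not smaller than a constant, because $\delta\leq R'+j$ and $j\leq t$.

The open $t$-neighborhoods of the seam lines are disjoint, so at most one line has $\delta<t$. For any other line, that neighborhood contains a unit disk within distance $\delta-t+2$ of $z_j$. Hence $O(e^{\delta-t})$ of the other lines are within distance $\delta$. Summing over integer values of $\delta$, the total is
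\[
O(e^{t+R/2})+\sum_{\delta\leq R'+j+1}O\big(e^{(R+\delta-j)/2}\big)=O(e^R).\qedhere
\]
\end{proof}

\subsection{Counting gluings of rings}

Take $V$ labelled rings and call their $nV=2E$ crosses \emph{slots}. A \emph{link} is a pair of distinct slots together with one of the four orientation-preserving isometries between them that make the two rings transverse. A \emph{gluing} is a set of disjoint links. A slot is \emph{free} if it belongs to no link.

A \emph{route} from $x_0$ to $y_k$ is a sequence of slots $x_0,y_0,\dots,x_k,y_k$ in which $x_i$ and $y_i$ are distinct slots of one ring and $y_i$ is linked to $x_{i+1}$. Once its first ring is placed in $\Sigma$, a route develops into a chain of rings along a geodesic of the tree. Its \emph{span} is the distance in $\Sigma$ between its first and last crosses. It is \emph{long} if its span exceeds $R/2$.

A route is \emph{closed} if $y_k$ is linked to $x_0$. Its development then continues periodically, and the period $h\in G$ is its \emph{holonomy}. A gluing is \emph{admissible} if $|h|>R$ for every closed route.

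A connected gluing with no free slot defines a surface $X=\Sigma/H$ of genus $E+1$. Every non-trivial element of $H$ is conjugate to the holonomy of a closed route. If the gluing is admissible, every closed geodesic of length at most $R$ on $X$ therefore lifts to a closed geodesic on $\Sigma$. So the systoles of $X$ are its $a$- and $c$-curves, and $X$ is a local maximum at height $L$ by Theorem \ref{thm:max}.

Each cross separates $\Sigma$ in the same way that the corresponding edge separates the tree. This has the following consequences.
\begin{enumerate}
\item[(i)] A route which contains a long route is long.
\item[(ii)] If a closed route with holonomy $h$ is cut at some of its links, then $|h|$ is at least the sum of the spans of the pieces. Moreover, $|h|$ is attained at a point of the first cross. Indeed, an $h$-invariant path must visit all the crosses of the development, in order.
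\item[(iii)] In an admissible gluing, a route from a slot to itself, or to the slot linked to it, is long. Indeed, its last cross is the image of its first cross under an element conjugate to the holonomy of a closed route, obtained by cyclic reduction. Now use Lemma \ref{lem:growth}(1).
\end{enumerate}

Given a gluing and a slot $x$, let $Z(x)$ consist of $x$ and of the slots $y$ that can be reached from $x$ by a route which is not long, or which would have $|h|\leq R$ if it were closed by some link between $y$ and $x$. The last cross of the development determines $y$, so $|Z(x)|\leq B$ by Lemma \ref{lem:growth} and (ii). Deleting links preserves admissibility and can only shrink $Z(x)$.

\begin{lem}\label{lem:add}
Add disjoint links $\{x_i,y_i\}$ between free slots of an admissible gluing. Suppose that beforehand $y_i\notin Z(x_i)$ for all $i$, and that all routes between any two distinct slots among the $x_i$ and $y_i$ are long. Then the new gluing is admissible.
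\end{lem}

\begin{proof}
A closed route that passes through new links at most once has $|h|>R$, by admissibility and the definition of $Z(x_i)$. Any other closed route is cut by the new links into at least two old routes. These are long by the hypothesis and (iii), so (ii) applies.
\end{proof}

Fix a \emph{chain} of $V-1$ links joining each ring to the next, and put $m=E-V+1$. Let $N_k$ be the number of admissible gluings which consist of the chain and $k$ further links. The chain has no closed route, so $N_0=1$.

\begin{prop}\label{prop:gluings}
If $m\geq8B$, then $N_m\geq(m/20000)^m$.
\end{prop}

\begin{proof}
We show that
\begin{equation}\label{eq:step}
N_{k+1}\geq\frac{(m-k)^2}{2048\,m}\,N_k\qquad\text{for }0\leq k<m.
\end{equation}
The result then follows from $m!\geq(m/e)^m$. Whenever we link two slots below, we use an arbitrary one of the four isometries.

A gluing counted by $N_k$ has $2(m-k)$ free slots. If $k<m/2$, there are at least $(m-k)^2$ ordered pairs of free slots $x,y$ with $y\notin Z(x)$. Each can be linked by Lemma \ref{lem:add}, and a given result arises in at most $2m$ ways.

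Suppose that $k\geq m/2$. Choose any two free slots $x$ and $y$, in at least $(m-k)^2$ ways. We perform two moves, the first of which serves to separate the free slots.

First choose a link $\{x',y'\}$ outside the chain and disjoint from $Z(x)\cup Z(y)$. There are at least $k-2B\geq m/4$ choices. Delete it and link $x$ to $x'$. The result is admissible by Lemma \ref{lem:add}. Any route from $y$ to $y'$ in the new gluing ends with an old route to $y'$ from $x$, $y$ or $x'$. That route is long by the choice of $y'$ or by (iii). So all routes from $y$ to $y'$ are now long, by (i).

In this new gluing, choose a link $\{x'',y''\}$ outside the chain and disjoint from $Z(y)\cup Z(y')$, again in at least $m/4$ ways. Delete it, link $y$ to $x''$, and link $y'$ to $y''$. Routes from $x''$ to $y''$ are long by (iii), so Lemma \ref{lem:add} applies.

We obtain a gluing counted by $N_{k+1}$. Both moves can be undone if we know the slots $y$, $y'$, $x$ and the isometries of the two deleted links. Hence each result arises in at most $16(2m)^3$ ways, which gives \eqref{eq:step}.
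\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $n$ below any fixed bound, the statement follows from \cite[Theorem 2]{FBR} after adjusting $C$ and $\beta$. So let $n\geq20$ be large. Put $E=g-1$ and $V=2E/n$. Then $m\geq(1-2/n)g\geq0.9E$, and $m\geq8B$ if $C$ is large. Each gluing in Proposition \ref{prop:gluings} gives a local maximum in $\M_g$ at height $L_n$.

A ring has $4n$ orientation-preserving symmetries that preserve its tiling. By Lemma \ref{lem:isom}, a given surface arises from at most $4nV=8E$ gluings, since the position of the first ring determines those of the others through the chain.

It remains to discard the surfaces with an automorphism $\varphi$ of prime order. By Lemma \ref{lem:isom}, $\varphi$ acts on the disjoint union of the rings, in one of at most $(8E)^V$ ways, and it preserves the gluing. Fix such an action.

If $\varphi$ preserves a slot, it preserves the linked slot too. It acts non-trivially on the corresponding octagon of $S$, so it reverses one of the two axes. It then reverses the cyclic order in one of the two rings, and such a ring has at most two invariant slots. Thus there are at most $4V$ invariant slots, and at most $(8E)^{2V}$ ways to link them. The other slots form at most $E$ orbits. Each orbit is linked either to itself, in at most $4$ ways, or to another orbit, in at most $8E$ ways. This gives at most $5^E(8E)^{E/2}$ possibilities.

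In total we discard at most $5^E(8E)^{E/2+3V}\leq5^E(8E)^{0.8E}$ gluings, which is less than $N_m/2$ since $E$ is large. The number of asymmetric surfaces is therefore at least
\[
\frac1{16E}\left(\frac m{20000}\right)^m\geq(\beta g)^{(1-2/n)g}.\qedhere
\]
\end{proof}

\subsection{Counting surfaces made of hexagons}

We need many cubic ribbon graphs with one face, or with two faces of equal length, which avoid the eigenvalue $\lambda$ of \eqref{eq:lambda}. The next lemma shows that only large graphs can have this eigenvalue.

\begin{lem}\label{lem:degree}
For the hexagon with $\omega=\cos(\pi/W)$, the degree of $\lambda$ over $\Q$ is at least a constant times $W/\log\log W$.
\end{lem}

\begin{proof}
Regard $\lambda$ and $\omega$ as analytic functions of $\theta\in(0,\pi)$ along the solution of \eqref{eq:tie} with $n=3$. We have $\lambda>-1$ at $\theta=\pi/2$. As $\theta\to\pi$, both $u$ and $p$ tend to infinity, so $\lambda\to-3$. Thus $\lambda$ is not constant.

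By \eqref{eq:tile} and \eqref{eq:tie}, the function field $\Q(e^u,\cos\theta)$ has transcendence degree one, and it contains $\lambda$ and $\omega^2$. So $\Phi(\lambda,\omega)=0$ for an irreducible rational polynomial $\Phi$ of positive degree in its second variable. By irreducibility, no value of the first variable makes $\Phi$ vanish identically. At each $\theta$ we therefore have $[\Q(\omega):\Q]\leq\deg\Phi\cdot[\Q(\lambda):\Q]$. The degree of $\cos(\pi/W)$ is half of Euler's totient of $2W$, which is at least a constant times $W/\log\log W$.
\end{proof}

Let $K$ be as in Proposition \ref{prop:closed}. A \emph{branch} is a finite connected graph of girth larger than $K$ with one vertex of degree $2$, the \emph{root}, and all other vertices of degree $3$. Its number of vertices is odd. Given branches $Y$ and $Y'$, let $Y*Y'$ be the branch obtained by joining a new root to their roots. Let $r_Y(z)$ be the diagonal entry of $(z-A_Y)^{-1}$ at the root, where $A_Y$ is the adjacency matrix. Then
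\begin{equation}\label{eq:green}
r_{Y*Y'}(z)=\frac1{z-r_Y(z)-r_{Y'}(z)}.
\end{equation}

A branch is \emph{basic} if it is obtained by subdividing an edge of a $2$-connected cubic graph with no non-trivial automorphism. For any fixed lower bound on the girth and all large even $q$, there are at least $(c_0q)^{q/2}$ such cubic graphs with $q$ vertices up to isomorphism, where $c_0>0$. This follows from theorems of Bollob\'as and Wormald; see \cite{Wor} and \cite[Section 6.2]{FBR}.

Fix a basic branch $Y$. For a much larger basic branch $Y'$, put $P=Y*Y'$, and choose a basic branch $P'$ with $|P'|=|P|$ and girth larger than $2|Y|+2$. The two branches have the same rooted universal cover. Only $P$ has a homotopically non-trivial closed walk of length at most $2|Y|+2$ at its root. Since $r_P$ and $r_{P'}$ are generating functions for closed walks at the root, they are distinct rational functions. Neither $P$ nor $P'$ has a non-trivial automorphism.

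\begin{proof}[Proof of Theorem \ref{B}]
If $g\equiv1\pmod3$, apply Theorem \ref{A} with $n=3$, for which $L_3\approx9.256$. Otherwise choose $F\in\{1,2\}$ so that $E=g+F-1$ is a multiple of $3$, and let $W=2E/F$ as in \eqref{eq:genus}.

\emph{The faces.} Choose multiples $k_1,k_2$ of $3$, both equal to $\log g+O(1)$, such that $k=k_1+k_2$ has the parity of $E$. Put
\[
V_1=\frac{E-2k_1-k_2}3,\qquad V_2=\frac{E-k_1-2k_2}3.
\]
Then $V_i\equiv k_i\pmod2$, so $V_i$ is a sum of $k_i$ odd numbers differing by at most $2$. Take $k$ branches of these sizes and join their roots to the $k$ vertices of a cycle. This gives a cubic graph $\Gamma$ with $E$ edges and girth larger than $K$.

Every finite connected graph has a ribbon structure with one face, since giving a half twist to an edge which lies on two different faces merges them. This settles the case $F=1$. For $F=2$, give each branch such a structure, thicken the cycle to an annulus, and attach the first $k_1$ branches to one side and the others to the other side. Counting corners, the two faces have lengths $2k_1+k_2+3V_1=E$ and $k_1+2k_2+3V_2=E$.

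\emph{The eigenvalue.} Let each branch be $Y_i*P$ or $Y_i*P'$, where $Y_1,\dots,Y_k$ are pairwise non-isomorphic basic branches of the required sizes. All these branches have $O(g/\log g)$ vertices. By Lemma \ref{lem:degree}, for large $g$ none of them has the eigenvalue $\lambda$, and $r_P(\lambda)\neq r_{P'}(\lambda)$. By \eqref{eq:green}, the two options for the $i$-th branch give two different finite values $r_i$ of its function $r$ at $\lambda$. Taking a Schur complement, $\lambda$ is an eigenvalue of $\Gamma$ if and only if
\[
\det\big(\lambda-A_0-\diag(r_1,\dots,r_k)\big)=0,
\]
where $A_0$ is the adjacency matrix of the cycle. This polynomial has degree one in each $r_i$, and the coefficient of $r_1\cdots r_k$ is $\pm1$. So it is non-zero for at least one of the $2^k$ choices. For that choice, $X$ is a local maximum in $\M_g$ of height less than $10$, by Proposition \ref{prop:closed} and Theorem \ref{thm:max}.

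\emph{The count.} An automorphism of $\Gamma$ permutes its $2$-connected components. So it fixes each $Y_i$ pointwise, and then everything else. By Lemma \ref{lem:isom}, an automorphism of $X$ therefore preserves each tile of $S$. An isometry of a band which preserves its three hexagons is trivial, so $X$ is asymmetric. By the same lemma, $X$ determines $\Gamma$, and hence the set of the $Y_i$. If $Y_i$ has $q_i+1$ vertices, then each $q_i$ has order $g/\log g$ and $\sum q_i=2g/3-O(\log g)$. The number of surfaces obtained is at least
\[
\frac1{k!}\prod_{i=1}^k\big((c_0q_i)^{q_i/2}-k\big)=g^{g/3-o(g)}.\qedhere
\]
\end{proof}

\subsection{The upper bound}

We start with a variant of Parlier's bound on the number of systoles \cite{Par}.

\begin{lem}\label{lem:near}
A surface of genus $g$ and height $\ell\geq1$ has $O(ge^{\ell/2})$ closed geodesics of length at most $\ell+3$.
\end{lem}

\begin{proof}
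The surface is covered by $O(g)$ disks of radius $1/2$. So it suffices to show that, for $z\in\HH$, there are $O(e^{\ell/2})$ non-trivial deck transformations $\gamma$ with $d(z,\gamma z)\leq\ell+4$. This is clear if $\ell\leq12$. Otherwise let $x$ and $y$ be the points at distance $\ell/4+3$ from $z$ on the segments towards $\gamma z$ and $\gamma^{-1}z$. Then $d(x,\gamma y)\leq\ell/2-2$. If the corresponding points for $\gamma'$ are within distance $1$ of $x$ and $y$, then $d(\gamma y,\gamma'y)\leq\ell-2$, so $\gamma=\gamma'$. Since $x$ and $y$ lie on a circle of length $O(e^{\ell/4})$, the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
At a critical point $X$, zero lies in the convex hull of the differentials of the lengths of the systoles \cite{Akr}. By Carath\'eodory's theorem, some convex combination $f$ of the lengths of at most $6g-5$ systoles has $df=0$ at $X$. Call this set of systoles a \emph{witness} for $X$.

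As in Bavard's finiteness argument \cite{Bav}, two points $X,X'$ of Teichm\"uller space with a common witness coincide. Indeed, say $\sys(X')\leq\sys(X)$. Length functions are strictly convex along Weil--Petersson geodesics, and any two points are joined by such a geodesic \cite{Wol}. So $X$ is the unique minimum of $f$, while $f(X')=\sys(X')\leq f(X)$.

Disjoint simple curves have independent length differentials, so the collar lemma gives $\sys(X)\geq1$. Take the Delaunay triangulation of a maximal $\frac1{10}$-separated subset of $X$. It has $O(g)$ edges and bounded degree, and its triangles lie in a fixed compact set of non-degenerate shapes. There are at most $(C_1g)^{2g}$ combinatorial possibilities \cite[Lemma 2.2]{KM}. Define the \emph{type} of $X$ to be this oriented triangulation together with its edge lengths rounded to multiples of $\varepsilon/L$. There are at most $g^{2g}L^{O(g)}$ types. If $\varepsilon$ is a small absolute constant, then surfaces of the same type are $(1+1/L)$-bi-Lipschitz.

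Fix a critical point $X_0$ of a given type and of height $\ell\leq L$, and use these maps to mark the others. Their systoles have length at most $(1+1/L)^2\ell\leq\ell+3$ on $X_0$. By Lemma \ref{lem:near}, their witnesses are sets of at most $6g$ curves from a fixed collection of $O(ge^{L/2})$. There are at most $(C_2e^{L/2})^{6g}$ such sets, which proves the first statement. For the second, take $L=2\log(4g-2)$.
\end{proof}

\section{The highest local maximum}\label{sec:top}

The gluing in the next lemma was used by Akrout and Muetzel \cite{AM} to study systolic ratios of Riemannian surfaces. Passing from a singular metric to a hyperbolic one in order to fill in missing genera is also a step in \cite{KS}.

\begin{lem}\label{lem:sum}
If $\M_{g_1}$ and $\M_{g_2}$ contain surfaces of height at least $L>0$, then so does $\M_{g_1+g_2}$.
\end{lem}

\begin{proof}
Let $X_1$ and $X_2$ be such surfaces. Slit each $X_i$ along an embedded geodesic segment $I_i$ of length $L/2$ and glue the slits crosswise. The result is a surface $Y$ of genus $g_1+g_2$, which is hyperbolic except at two cone points of angle $4\pi$. The slits become a circle $I$ of length $L$.

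Let $\gamma$ be a shortest non-contractible loop in $Y$. If it is contained in $I$ or disjoint from it, its length is at least $L$. Otherwise each component $\alpha$ of $\gamma\setminus I$ is a geodesic arc in some $X_i$ with endpoints on $I_i$. Together with the segment $\alpha'\subset I_i$ between its endpoints, it forms a non-contractible loop in $X_i$. Thus $\ell(\alpha)\geq L-\ell(\alpha')\geq L/2$. If there are at least two components, then $\ell(\gamma)\geq L$. If there is only one, the rest of $\gamma$ projects to a path in $I_i$ between the endpoints of $\alpha$, so $\ell(\gamma)\geq\ell(\alpha)+\ell(\alpha')\geq L$.

Finally, write the metric of $Y$ as $e^{2\psi}$ times the hyperbolic metric in its conformal class. We follow Ahlfors \cite{Ahl}. The function $\psi$ tends to $-\infty$ at the cone points and satisfies $\Delta\psi=e^{2\psi}-1$ elsewhere. At its maximum this gives $\psi\leq0$. So every curve is at least as long in the hyperbolic metric as in $Y$.
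\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We use three known results.
\begin{enumerate}
\item Buser and Sarnak \cite{BS}: there are constants $\nu,c_1>0$ such that for every large prime $q$ there is a surface of genus $g_q=\nu(q^3-q)+1$ and height at least $4\log q-c_1$.
\item Hua \cite[Theorem 11]{Hua}: an integer $M\geq2$ has $O(M^2/\log^9M)$ representations as a sum of nine numbers $(q^3-q)/6$ with $q$ prime. This is the upper bound contained in his asymptotic formula for integer-valued polynomials of degree three.
\item Erd\H os and Graham \cite{EG}: given $k\geq2$ distinct integers in $[1,M]$ with greatest common divisor $1$, every integer larger than $2M^2/k$ is a sum of them, with repetitions allowed.
\end{enumerate}

Let $x$ be large, and let $\mathcal G$ be the set of genera in which there is a surface of height at least $4\log x-c_1$. By Lemma \ref{lem:sum}, $\mathcal G$ is closed under addition. It contains $g_q$ for every prime $q\in[x,2x]$. Passing to a double cover shows that it also contains $2g_q-1$, which is coprime to $g_q$.

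The number of $9$-tuples of primes in $[x,2x]$ has order $x^9/\log^9x$. By (2), each integer equals $g_{q_1}+\dots+g_{q_9}$ for $O(x^6/\log^9x)$ of them. So $\mathcal G$ contains at least $c_2x^3$ integers of size $O(x^3)$, with greatest common divisor $1$. By (3), it contains every integer $g\geq c_3x^3$. Here $c_2,c_3>0$ are independent of $x$. Taking $x=(g/c_3)^{1/3}$ proves the theorem for large $g$, and increasing $C$ covers the rest.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahl} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938).

\bibitem{Akr} H. Akrout, \emph{Singularit\'es topologiques des systoles g\'en\'eralis\'ees}, Topology 42 (2003).

\bibitem{AM} H. Akrout and B. Muetzel, \emph{Construction of surfaces with large systolic ratio}, arXiv:1311.1449.

\bibitem{Bav} C. Bavard, \emph{Systole et invariant d'Hermite}, J. Reine Angew. Math. 482 (1997).

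\bibitem{Bea} A. F. Beardon, \emph{The geometry of discrete groups}, Springer, 1983.

\bibitem{BM} J. Benavides Luna and P. G. P. Murillo, \emph{Systole and kissing number of closed hyperbolic surfaces}, arXiv:2611.24824.

\bibitem{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994).

\bibitem{Cai} Y. Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem{EG} P. Erd\H os and R. L. Graham, \emph{On a linear diophantine problem of Frobenius}, Acta Arith. 21 (1972).

\bibitem{ES} P. Erd\H os and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg 12 (1963).

\bibitem{FBR} M. Fortier Bourque and K. Rafi, \emph{Local maxima of the systole function}, J. Eur. Math. Soc. 24 (2022); arXiv:1807.08367.

\bibitem{Gao} Y. Gao, \emph{An upperbound for the number of critical points of the systole function on the surface moduli space}, arXiv:2105.06739.

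\bibitem{Gar} F. P. Gardiner, \emph{Schiffer's interior variation and quasiconformal mapping}, Duke Math. J. 42 (1975).

\bibitem{GM} W. M. Goldman and G. A. Margulis, \emph{Flat Lorentz $3$-manifolds and cocompact Fuchsian groups}, Contemp. Math. 262 (2000).

\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, Transl. Math. Monographs 13, Amer. Math. Soc., 1965.

\bibitem{KM} J. Kahn and V. Markovi\'c, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).

\bibitem{KS} M. G. Katz and S. Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, arXiv:2407.02041.

\bibitem{LS} N. Linial and M. Simkin, \emph{A randomized construction of high girth regular graphs}, arXiv:1911.09640.

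\bibitem{LP} M. Liu and B. Petri, \emph{Random surfaces with large systoles}, arXiv:2312.11428.

\bibitem{Par} H. Parlier, \emph{Kissing numbers for surfaces}, J. Topol. 6 (2013).

\bibitem{Pet} B. Petri, \emph{Hyperbolic surfaces with long systoles that form a pants decomposition}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{PW} B. Petri and A. Walker, \emph{Graphs of large girth and surfaces of large systole}, Math. Res. Lett. 25 (2018).

\bibitem{Sch93} P. Schmutz, \emph{Riemann surfaces with shortest geodesic of maximal length}, Geom. Funct. Anal. 3 (1993).

\bibitem{Sch98} P. Schmutz Schaller, \emph{Geometry of Riemann surfaces based on closed geodesics}, Bull. Amer. Math. Soc. 35 (1998).

\bibitem{Sin} D. Singerman, \emph{Finitely maximal Fuchsian groups}, J. London Math. Soc. (2) 6 (1972).

\bibitem{Wol} S. A. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

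\bibitem{Wor} N. C. Wormald, \emph{Models of random regular graphs}, in: Surveys in combinatorics 1999, Cambridge Univ. Press, 1999.

\end{thebibliography}

\end{document}
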